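# The maximum agreement subtree of two random trees has a scaling limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the size of the maximum agreement subtree of two independent uniform binary trees with $n$ labelled leaves, divided by $n^\beta$, converges to a positive, non-constant random variable, for some $\beta<1/2$. This settles conjectures of Aldous; even the existence of the exponent was open. In the natural coupling the convergence is almost sure, and the limit is a function of the two limiting Brownian trees. We prove the same for Yule–Harding trees, and for the largest common binary subtree of two independent discrete stable trees with arbitrary indices.

## 1. Introduction

Given two trees with leaves labelled by $[n]$, a *maximum agreement subtree* (MAST) is given by a largest set of labels on which they induce the same tree. Its size is a standard measure of similarity in phylogenetics, and a tree analogue of the longest increasing subsequence.

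Curien and Haas [CH] showed that stable trees can be coupled so as to be nested. In their coupling, Marchal's discrete $\alpha$-stable tree contains a uniform binary tree on about $n^{2-2/\alpha}$ of its leaves, and the normalised number of these leaves converges almost surely. We ask how much of one tree is hidden in the other when the two are *independent*. For two Brownian trees this is the MAST problem.

**Previous results.** For two independent uniform binary trees:

- Bryant, McKenzie and Steel [BMS] proved the upper bound $O(\sqrt n)$. Budzinski and Sénizergues [BS] improved it to $n^{1/2-\varepsilon}$, with $\varepsilon=10^{-338}$.
- Lower bounds on the mean with exponents $1/8$, $0.366$ and $0.4464$ are due to Bernstein et al. [B+], Aldous [A3] and Khezeli [K], respectively.
- Aldous conjectured that the mean is $n^{\beta+o(1)}$ for some $\beta<1/2$ [A2], and that the normalised size has a non-degenerate limit [A3, Conjecture 6]. He remarked in [A3] that he saw no methodology for proving that $\beta$ exists. See [Bä+] for a recent account of the problem.

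For Yule–Harding trees, [B+] gives a polynomial lower bound and the upper bound $O(\sqrt n)$. A scaling limit is known for a related optimisation problem on a single signed tree [AB+].

**Models.** We consider pairs $(t_n,t_n')_{n\ge1}$ of independent growing rooted trees.

- *Stable models*, with $\alpha,\alpha'\in(1,2]$. The trees are Marchal's chains [Ma] with parameters $\alpha$ and $\alpha'$. The $\alpha$-chain starts from an edge joining the root $0$ to the leaf $1$. Each new leaf is attached to an edge, with weight $\alpha-1$, or to a vertex of degree $d\ge3$, with weight $d-1-\alpha$. For $\alpha=\alpha'=2$ both trees are uniform binary trees; we call this the *uniform model*.
- *Yule model.* Split $[0,1]$ recursively at uniform points. Then $t_n$ is the genealogy of the first $n$ points of an i.i.d. uniform sequence, and it has the Yule–Harding law.

In each case $t_n$ and $t'_n$ are induced by i.i.d. leaves of independent limiting measured trees $T$ and $T'$. In the stable models these are stable trees [CH, Theorem 5].

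Let $M_n$ be the largest size of a set $A\subset[n]$ on which $t_n$ and $t_n'$ induce the same rooted *binary* tree. If either tree is binary, this is the usual rooted MAST. In the uniform and Yule models, let $M_n^\circ$ be the size of the unrooted MAST.

**Theorem.** *In each model there are $\beta\in(0,1/2)$ and a measurable function $X$ of $(T,T')$ such that*
$$n^{-\beta}M_n\longrightarrow X\qquad\text{almost surely and in every }L^p,\ p<\infty .$$
*The variable $X$ is almost surely positive and has unbounded support. In the uniform and Yule models the same holds for $M_n^\circ$, with the same $\beta$ and a limit $X^\circ\ge X$.*

In particular $\mathbb E M_n^\circ\sim c\,n^\beta$ for uniform trees, with no logarithmic or oscillating correction, and $\beta\ge0.4464$ by [K]. The inequality $\beta<1/2$ is new outside the uniform model, and our proof does not use [BS]. We do not determine the value of $\beta$.

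**Method.** An optimal set splits into optimal sets of smaller pairs of subtrees. The difficulty is that the optimiser chooses these pairs, so they could be exceptional. Proposition 5 shows that most are not, however small they are relative to the whole trees. We use it to obtain the exponent, to rule out oscillations, and to compare different scales.

Two ingredients come from earlier work on the problem. Property (H4) below is Aldous's recursion [A3], and the idea that mismatched masses cause a loss at every scale is from [BS]. Separating the largest term in Lemma 3 is in the spirit of the Hoffmann-Jørgensen inequality.

## 2. Setting

### Subtrees

The tree $T$ is rooted and carries a non-atomic probability measure on its leaves. We write $|U|$ for the mass of $U$. In the Yule model, $T$ is the infinite binary tree and its leaves are its ends. Distances play no role.

A *proper subtree* $U$ is a component of $T\setminus\{b\}$ not containing the root, where $b$ is a branch point, called the root of $U$. We also count $T$ as a subtree. There are countably many subtrees, all of positive mass. Let $\hat U$ be $U$ rescaled to mass $1$.

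For proper $U$, let $U^*$ be the union of the other subtrees with the same root, and put $w(U)=|U||U^*|$. The sets $U\times U^*$ are disjoint, so $\sum_Uw(U)\le1$. The *bushes* of a leaf $x$ are the sets $U^*$ with $U\ni x$.

For $0<u<1$ let
$$\mathcal L(u)=\{U:\ |U|\le u<|U|+|U^*|\},\qquad \mathcal L(1)=\{T\}.$$
The members of $\mathcal L(u)$ are disjoint. Primes denote the same objects in $T'$.

### Agreement sets and boxes

Let $\Pi$ be a Poisson process on $T\times T'\times(0,\infty)$ whose intensity is the product of the mass measures and Lebesgue measure. Put $\omega=(T,T',\Pi)$. Let $\Pi_\lambda\subset T\times T'$ consist of the points whose third coordinate, called time, is at most $\lambda$.

A finite subset of $T\times T'$ is an *agreement set* if its two coordinates induce the same rooted binary tree. Subsets of agreement sets are agreement sets. Let $F_\lambda$ be the largest size of an agreement set in $\Pi_\lambda$, and let $a(\lambda)=\mathbb EF_\lambda$. Thinning an optimal set gives
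$$\mathbb E[F_{\theta\lambda}\mid T,T']\le\theta\,\mathbb E[F_\lambda\mid T,T']\qquad(\theta\ge1).\tag{1}$$

A *box* is a product of subtrees $P=U\times U'$. Its *area* is $s(P)=|U||U'|$. If both factors are proper, put $w(P)=w(U)w(U')$, so that $\sum_Pw(P)\le1$.

Let $\omega_P$ consist of $\hat U$, $\hat U'$ and the restriction of $\Pi$ to $P$, with times multiplied by $s(P)$. A *functional* is a family $G=(G_\lambda)$ of non-negative measurable functions of $\omega$. We write
$$G_\lambda(P)=G_{\lambda s(P)}(\omega_P).$$
Thus $F_\lambda(P)$ is the largest size of an agreement set in $\Pi_\lambda\cap P$.

Two boxes are *separated* if their first factors are disjoint and their second factors are disjoint. A finite family of separated boxes is *compatible* if choosing one point in each gives an agreement set. A union of agreement sets, one in each box of such a family, is an agreement set. Hence $F$ is *superadditive*:
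$$F_\lambda\ge\sum_iF_\lambda(P_i)\quad\text{for every compatible family }(P_i).\tag{2}$$

### Five properties

We use only the following properties, which are verified in the appendix. Properties of $T$ also hold for $T'$.

**(H1) Branching.** Sum over $k$-tuples of disjoint proper subtrees. Let $T^-$ be the tree obtained by deleting them and recording their roots and masses. For $\varphi\ge0$,
$$\mathbb E\sum\varphi(T^-,\hat U_1,\dots,\hat U_k)=\mathbb E\sum\varphi(T^-,T_1,\dots,T_k),$$
where the $T_i$ are independent copies of $T$, independent of $T$. Consequently, in the expectation of a sum over tuples of separated boxes, the $\omega_P$ may be replaced by independent copies of $\omega$.

**(H2) Lines.** For each $u$, almost surely $\mathcal L(u)$ covers almost every leaf. Hence every subtree of mass at most $u$ lies in a member of $\mathcal L(u)$.

**(H3) Paths.** For some $q\in(0,1)$, the variable $S=1+\sup_x\sum_{U\ni x}|U^*|^q$ has all moments. The same holds for $S'$, with an exponent $q'$. Define $\rho$ by $1/\rho=1/q+1/q'$.

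**(H4) Growth.** There are $\gamma\in(\rho,1)$ and $C_0\ge1$ with $a(s\lambda)\le C_0s^\gamma a(\lambda)$ for all $\lambda>0$ and $s\le1$.

**(H5) Densities.** The measures $\mathbb E\sum_{U\text{ proper}}\delta_{|U|}$ and $\mathbb E\sum_{P,Q\text{ separated}}\delta_{(s(P),s(Q))}$ vanish on Lebesgue-null sets. Moreover, $(1/4,1/4)$ is in the support of the pair of areas of a random fork.

A *random fork* is the compatible pair $(P_1,P_2)$ obtained by sampling two leaves in each tree and taking the subtrees that contain them at their branch point. A given pair of sibling subtrees is selected with probability equal to the product of their masses. So by (H1), $\omega_{P_1}$ and $\omega_{P_2}$ are independent copies of $\omega$, independent of the areas.

Fix once and for all
$$\sigma=\frac{\gamma-\rho}4,\qquad r\in(0,1)\ \text{ with }\ C_0r^\sigma\le\frac14,\qquad m=1+r^{-2}.$$
Constants $c,C,C_p$ may depend on these choices.

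## 3. Combs and pieces

A sequence $U_1,\dots,U_k$ of disjoint subtrees is *aligned* if, for a leaf $x\in U_k$, the subtrees $U_1,\dots,U_{k-1}$ lie in distinct bushes of $x$, met in this order from the root. A *comb* is a sequence of boxes $U_i\times U_i'$ such that $(U_i)$ is aligned and either $(U_i')$ or its reverse is aligned. Single boxes and subsequences of combs are combs.

For an aligned sequence, $\sum|U_i|^q\le S$. By Hölder's inequality, every comb satisfies
$$\sum_is(P_i)^\rho\le W:=S^{\rho/q}S'^{\rho/q'},\tag{3}$$
and $W$ has all moments. Define:

- $D_\lambda(u)$, the maximum of $\sum_iF_\lambda(P_i)$ over combs with all areas at most $u$;
- $R_\lambda$, the maximum number of points of $\Pi_\lambda$ in a comb with all areas at most $2/\lambda$.

Let $A$ be an agreement set with common binary tree $\tau$. Give the top ancestor of $\tau$, which we call its root, the box $T\times T'$. For any other vertex $v$, the parent of $v$ corresponds to a branch point in each tree. Let $P_v$ be the product of the two subtrees rooted at these points that contain the clade of $v$. The boxes of an antichain of $\tau$ form a compatible family.

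Of two siblings, call the one of smaller area *light*. A light vertex $v$ with sibling $\bar v$ satisfies
$$w(P_v)\ge s(P_v)s(P_{\bar v})\ge s(P_v)^2.\tag{4}$$
The *heavy path* from a vertex follows non-light children until it reaches a leaf. The boxes of the light children along it form a comb.

For $\lambda\ge1$, take an optimal agreement set in $\Pi_\lambda$, breaking all ties by the order of the Poisson times. *Select* each light vertex of area at most $r$ that has no strict ancestor of the same kind. The *pieces* are the boxes of those selected vertices whose area is at least $1/\lambda$.

**Lemma 1.** *The pieces form a compatible family, which is a union of at most $m$ combs. Each piece has $1/\lambda\le s(P)\le r$ and $w(P)\ge s(P)^2$. Moreover,*
$$0\le F_\lambda-\sum_{\rm pieces}F_\lambda(P)\le m(1+R_\lambda).$$

*Proof.* By (4), at most $r^{-2}$ light vertices have area greater than $r$. Consider the heavy paths from these vertices and from the root. Every selected vertex is a light child along one of these paths. Every leaf outside the selected clades is the end of one of them. The selected boxes of area less than $1/\lambda$ contain at most $mR_\lambda$ points. ∎

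## 4. A priori estimates

**Lemma 2.** *For all $p<\infty$ and $\lambda\ge1$, we have $\|1+R_\lambda\|_p\le C_p\lambda^{\rho+\sigma}\le C_p'\lambda^{-3\sigma}a(\lambda)$.*

*Proof.* The second inequality follows from $a(\lambda)\ge c\lambda^\gamma$, a consequence of (H4).

We have $R_\lambda\le IJ$. Here $I$ is the largest number of points of $\Pi_\lambda$ in a box of area at most $2/\lambda$, and $J$ is the largest length of a comb whose boxes all meet $\Pi_\lambda$.

Let $U_j(x)$ be the member of $\mathcal L(2^{-j})$ containing $x$, and let $n=(\lfloor\log_2\lambda\rfloor-2)_+$. A box of area at most $2/\lambda$ containing a Poisson point $(x,x')$ lies in $U_j(x)\times U'_{n-j}(x')$ for some $0\le j\le n$. These boxes have area at most $8/\lambda$. The Mecke formula [LP] gives
$$\mathbb EI^k\le\lambda(n+1)\,\mathbb E(1+\mathrm{Poisson}(8))^k .$$
Taking $k$ large yields $\|I\|_{2p}\le C_p\lambda^\sigma$.

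Given $T$ and a leaf $x$, the probability that $k$ random leaves lie in distinct bushes of $x$, in order, is the $k$-th elementary symmetric function of the bush masses. Since $q<1$, this is at most $(S^k/k!)^{1/q}$. Counting $(k+1)$-tuples of Poisson points gives
$$\mathbb P(J>k\mid T,T')\le2\lambda^{k+1}(W^k/k!)^{1/\rho}\le2\lambda\,(eW\lambda^\rho/k)^{k/\rho}.$$
This is at most $2\lambda e^{-k}$ when $k\ge e^2W\lambda^\rho$. Hence $\|J\|_{2p}\le C_p\lambda^\rho$. ∎

The next lemma bounds a sum over the pieces by a small term plus a term with better integrability. It needs no information on how the optimiser chooses the pieces.

**Lemma 3.** *Let $p\ge2/\sigma$, $\lambda\ge1$ and $\kappa>0$. Let $G$ be a functional with $\|G_{\lambda s}\|_p\le\kappa s^{\rho+2\sigma}$ for all $s\in[1/\lambda,r]$. Then*
$$\sum_{\rm pieces}G_\lambda(P)\le\kappa(Z_1+Z_2),\qquad\|Z_1\|_p\le r^\sigma,\quad\|Z_2\|_{3p/2}\le C_p,$$
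*for non-negative variables $Z_1,Z_2$, where $C_p$ does not depend on $G,\lambda,\kappa$.*

*Proof.* For every box $P$ with proper factors and area in $[1/\lambda,r]$, put
$$\xi_P=\frac{w(P)^{1/p}\,G_\lambda(P)}{\kappa\,s(P)^{\rho+2\sigma}}.$$
Let $\xi'=\sup_P\xi_P$, and let $\xi''$ be the supremum of $\min(\xi_P,\xi_Q)$ over separated pairs. By (H1), for one box and for two,
$$\mathbb E\xi'^{\,p}\le\mathbb E\sum_Pw(P)\le1,\qquad
\mathbb E\xi''^{\,2p}\le\mathbb E\sum_{P,Q\text{ separated}}\xi_P^p\xi_Q^p\le\mathbb E\sum_{P,Q}w(P)w(Q)\le1 .$$

A piece has $w(P)^{-1/p}\le s(P)^{-2/p}\le s(P)^{-\sigma}$, so $G_\lambda(P)\le\kappa s(P)^{\rho+\sigma}\xi_P$. The piece with the largest $\xi_P$ therefore contributes at most $\kappa r^\sigma\xi'$. All other pieces have $\xi_P\le\xi''$, so by (3) they contribute at most $\kappa mW\xi''$ in total.

Take $Z_1=r^\sigma\xi'$ and $Z_2=mW\xi''$. Hölder's inequality gives $\|Z_2\|_{3p/2}\le m\|W\|_{6p}$. ∎

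**Lemma 4.** *Let $p<\infty$ and $\lambda\ge1$.*

1. *$\|F_\lambda\|_p\le C_p\,a(\lambda)$.*
2. *$\|D_\lambda(u)\|_p\le C_p\,u^{3\sigma}a(\lambda)$ for $1/\lambda\le u\le1$.*
3. *For each $\delta>0$ there are $c>0$ and $\lambda_0\ge1$ with $\mathbb P(F_\lambda\le c\,a(\lambda))\le\delta$ for all $\lambda\ge\lambda_0$.*

*Proof.* We may assume $p\ge2/\sigma$.

(1) Fix $\bar\lambda$ and let $\Gamma=\sup_{1\le\lambda\le\bar\lambda}\|F_\lambda\|_p/a(\lambda)$, which is finite. For $\lambda\le\bar\lambda$, Lemma 3 applies to $G=F$ with $\kappa=C_0\Gamma a(\lambda)$. By Markov's inequality, $\{F_\lambda>t\,a(\lambda)\}$ has probability at most $1/t$. Using Lemmas 1–3 and Hölder's inequality on this event,
$$\|F_\lambda\|_p/a(\lambda)\le t+\Gamma/4+C_p\Gamma t^{-1/(3p)}+C_p .$$
Choose $t$ with $C_pt^{-1/(3p)}\le1/4$. This bounds $\Gamma$ independently of $\bar\lambda$.

(2) Let $\mathcal N$ be the set of boxes with factors in $\bigcup_{j\ge0}\mathcal L(2^{-j})$ and $\bigcup_{j\ge0}\mathcal L'(2^{-j})$. Then $\sum_{\mathcal N}s(P)^2\le4$. By (H2), every box lies in a member of $\mathcal N$ of at most four times its area. Put
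$$Z=\sup\Big\{\frac{F_\lambda(P)}{a(\lambda)s(P)^{\gamma-\sigma}}:\ P\in\mathcal N,\ s(P)\ge1/\lambda\Big\}.$$
By (H1), (H4) and part 1, $\mathbb EZ^p\le C_p\mathbb E\sum_{\mathcal N}s(P)^{p\sigma}\le 4C_p$. Since $\gamma-\sigma=\rho+3\sigma$, (3) gives
$$D_\lambda(u)\le R_\lambda+4ZWu^{3\sigma}a(\lambda).$$
Apply Lemma 2 and Hölder's inequality, recalling that $p$ is arbitrary.

(3) Let $\pi(c)=\limsup_{\lambda\to\infty}\mathbb P(F_\lambda\le c\,a(\lambda))$ and $\pi_0=\lim_{c\downarrow0}\pi(c)$. Part 1 and the Paley–Zygmund inequality give $\pi_0<1$. Take a random fork, with areas $s_1,s_2$. By (1), $a(\lambda)\le a(\lambda s_i)/s_i$. So (2) and the reverse Fatou lemma give
$$\pi(c)\le\mathbb E[\pi(c/s_1)\pi(c/s_2)].$$
Hence $\pi_0\le\pi_0^2$, and $\pi_0=0$. ∎

## 5. An optimal set uses typical boxes

From now on $p=2/\sigma$, unless stated otherwise.

Fix $\lambda\ge1$. The pieces of a box $P$ are the pieces of $\omega_P$ at intensity $\lambda s(P)$, viewed as boxes inside $P$. Starting from $T\times T'$ and taking pieces repeatedly, we obtain a finite family tree of boxes. We call its members *descendants*, including $T\times T'$ itself.

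For $\Lambda\ge1$, let $\mathcal C_{\lambda,\Lambda}$ consist of the descendants $P$ that satisfy $\lambda s(P)\le\Lambda$ and have no strict ancestor with this property. This is a compatible family. If $\lambda>\Lambda$, its members satisfy $w(P)\ge s(P)^2$, because this inequality is invariant under rescaling.

Given $K>1$ and a measurable set $B$ of pairs $(\nu,\omega)$, call $P\in\mathcal C_{\lambda,\Lambda}$ *good* if
$$\lambda s(P)\ge\Lambda/K\qquad\text{and}\qquad(\lambda s(P),\omega_P)\notin B .$$
Put
$$N_\lambda=F_\lambda-\sum_{P\text{ good}}F_\lambda(P).$$

**Proposition 5.** *For every $\varepsilon\in(0,1)$ there are $\eta\in(0,1)$ and $K>1$ with the following property. Suppose that $\Lambda\ge K$ and that $\mathbb P((\nu,\omega)\in B)\le\eta$ for all $\nu\in[\Lambda/K,\Lambda]$. Then for all $\lambda>\Lambda$,*
$$\|(N_\lambda-\varepsilon F_\lambda)_+\|_p\le\varepsilon\,(\Lambda/\lambda)^\sigma a(\lambda).$$

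The point is that $\eta$ and $K$ do not depend on $\lambda/\Lambda$.

*Proof.* Define a non-decreasing function $v\le\varepsilon$ by
$$v(\lambda)=0\quad(\lambda\le\Lambda),\qquad v(\lambda)=\varepsilon\big(1-\tfrac12(\Lambda/\lambda)^\sigma\big)\quad(\lambda>\Lambda).$$
Let $G_\lambda=(N_\lambda-v(\lambda)F_\lambda)_+$ for $\lambda\ge\Lambda/K$, and $G_\lambda=0$ otherwise. We will choose $\delta\le\varepsilon$, and then $K$ and $\eta$, so that
$$\|G_\lambda\|_p\le\delta(\Lambda/\lambda)^\sigma a(\lambda)\qquad\text{for all }\lambda.\tag{5}$$
We prove (5) for $\lambda\le\Lambda r^{-j}$ by induction on $j\ge0$.

For $\lambda\in[\Lambda/K,\Lambda]$ we have $G_\lambda=F_\lambda\mathbf 1_B$. Its norm is at most $C\eta^{1/(2p)}a(\lambda)$ by Lemma 4(1). So (5) holds if $\eta$ is small in terms of $\delta$.

Now let $\lambda>\Lambda$, assume (5) up to $r\lambda$, and write $y=(\Lambda/\lambda)^\sigma$. Since $r^{-\sigma}\ge4$, we have
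$$v(\lambda)-v(r\lambda)\ge\varepsilon y/2,$$
whether or not $r\lambda>\Lambda$. By (5) and (H4), Lemma 3 applies to $G$ with $\kappa=C_0\delta y\,a(\lambda)$. By construction,
$$N_\lambda=\Big(F_\lambda-\sum_{\rm pieces}F_\lambda(P)\Big)+\sum_{\rm pieces}N_\lambda(P).$$

Let $u=\Lambda/(K\lambda)\in[1/\lambda,1]$. The pieces of area less than $u$ contribute at most $mD_\lambda(u)$ to the last sum. Each other piece satisfies $N_\lambda(P)\le G_\lambda(P)+v(r\lambda)F_\lambda(P)$. Therefore
$$G_\lambda\le\kappa Z_1+\big(\kappa Z_2-\varepsilon yF_\lambda/2\big)_++m\big(1+R_\lambda+D_\lambda(u)\big).$$
We bound the three terms in $L^p$.

*First term.* Its norm is at most $\delta y\,a(\lambda)/4$, by the choice of $r$.

*Second term.* It vanishes outside the event $E=\{\varepsilon F_\lambda<2C_0\delta a(\lambda)Z_2\}$. By Hölder's inequality its norm is at most $C\delta y\,a(\lambda)\mathbb P(E)^{1/(3p)}$. For any $c>0$,
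$$\mathbb P(E)\le\mathbb P(F_\lambda\le c\,a(\lambda))+C\delta/(\varepsilon c).$$
Choose $c$ and $\lambda_0$ by Lemma 4(3), and then $\delta$, so that the norm is at most $\delta y\,a(\lambda)/2$ whenever $\lambda\ge\lambda_0$. We require $K\ge\lambda_0$.

*Third term.* By Lemmas 2 and 4(2), its norm is at most $Cu^{3\sigma}a(\lambda)\le CK^{-3\sigma}y\,a(\lambda)$. This is at most $\delta y\,a(\lambda)/4$ if $K$ is large.

None of these choices depends on $\lambda$, $\Lambda$ or $B$. This proves (5), and with it the proposition. ∎

## 6. The exponent

**Proposition 6.** *There is $\beta\ge\gamma$ such that $c\lambda^\beta\le a(\lambda)\le C\lambda^\beta$ for all $\lambda\ge1$.*

*Proof.* Take $\eta,K$ from Proposition 5 with $\varepsilon=1/4$. Its conclusion then gives $\mathbb E\sum_{\rm good}F_\lambda(P)\ge a(\lambda)/2$. Take $c,\lambda_0$ from Lemma 4(3) with $\delta=\eta/2$, and put $\Lambda_0=K\lambda_0$. Let $\theta\ge1$ and $\lambda>\Lambda_0$, and let $c'$ be a small constant.

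First take $\Lambda=\Lambda_0$ and $B=\{F_{\theta\nu}<c'a(\theta)F_\nu\}$. For $\nu\in[\lambda_0,\Lambda_0]$, the probability of $B$ is at most
$$\eta/2+\mathbb P(F_\nu>c/c')\le\eta/2+c'\Lambda_0/c\le\eta .$$
By (2), $F_{\theta\lambda}\ge c'a(\theta)\sum_{\rm good}F_\lambda(P)$. Hence $a(\theta\lambda)\ge c'a(\theta)a(\lambda)/2$.

Next take $\Lambda=\theta\Lambda_0$ and $B=\{F_{\nu/\theta}<c'F_\nu/a(\theta)\}$. For $\nu\in[\theta\lambda_0,\theta\Lambda_0]$, the probability of $B$ is at most
$$\mathbb P(F_{\nu/\theta}=0)+\mathbb P(F_\nu>a(\theta)/c')\le\eta/2+c'\Lambda_0\le\eta,$$
where we used (1). Applying Proposition 5 at intensity $\theta\lambda$, and (2) at intensity $\lambda$, gives $a(\lambda)\ge c'a(\theta\lambda)/(2a(\theta))$.

The range $1\le\lambda\le\Lambda_0$ is covered by (1). Thus
$$|\log a(\theta\lambda)-\log a(\theta)-\log a(\lambda)|\le C\qquad(\theta,\lambda\ge1).$$
By Fekete's lemma, $\beta=\lim\log a(\lambda)/\log\lambda$ exists. Iterating the last display gives $|n^{-1}\log a(\lambda^n)-\log a(\lambda)|\le C$. Letting $n\to\infty$ gives the bounds, and (H4) gives $\beta\ge\gamma$. ∎

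Put $Y_\lambda=\lambda^{-\beta}F_\lambda$. By Lemma 4, $(Y_\lambda)_{\lambda\ge1}$ has bounded moments of all orders, and $\log Y_\lambda$ is tight as $\lambda\to\infty$.

## 7. Compactness

**Lemma 7.** *Every sequence $\lambda_n\to\infty$ has a subsequence along which $Y_{\lambda_n}$ converges in $L^2$ to a function of $(T,T')$.*

*Proof.* Fix $0<u'<u<1$. Let $\mathcal U$ be the set of members of $\mathcal L(u)$ of mass greater than $u'$, and define $\mathcal U'$ likewise. Let $\tilde F$ be the largest size of an agreement set in $\Pi_\lambda\cap(\bigcup\mathcal U\times\bigcup\mathcal U')$.

*Step 1: $0\le F_\lambda-\tilde F\le2D_\lambda(u')/u$.* Let $A$ be optimal. Consider the members of $\mathcal L(u)\setminus\mathcal U$ that contain a first coordinate of $A$. The root of each has mass greater than $u$ above it. These roots therefore lie on at most $1/u$ ancestral lines, and we split the members into at most $1/u$ classes accordingly.

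Order one class $U_1,\dots,U_k$ by the heights of the roots. Since the tree of $A$ is binary, this sequence is aligned. The sets $A\cap(U_i\times T')$ are clades of the tree induced by their union. Let $U_i'$ be the second factor of the box of the $i$-th clade. Then $(U_i\times U_i')$ is a comb with areas at most $u'$, so the class contains at most $D_\lambda(u')$ points of $A$. The second coordinate is treated in the same way.

*Step 2: fine details have little influence.* Let $f=\mathbb E[\tilde F\mid T,T']$. Adding a point changes $\tilde F$ by $0$ or $1$. By the Poisson Poincaré inequality and the Mecke formula [LP], its variance given $T,T'$ is at most the mean number of points whose removal decreases it. These points lie in every optimal set. So $\mathbb E(\tilde F-f)^2\le a(\lambda)$.

Let $\mathcal G$ record the masses of the members of $\mathcal U$ and $\mathcal U'$, and the two finite genealogies that they induce. By (H1), given $\mathcal G$ the rescaled members are independent copies of $T$ and $T'$.

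For $U\in\mathcal U$, define $f_U$ like $f$, but after deleting the points of $U\times T'$. It does not depend on $\hat U$. If $\tilde A$ is optimal for $\tilde F$ and $n_U=\#(\tilde A\cap(U\times T'))$, then
$$0\le f-f_U\le\mathbb E[n_U\mid T,T'],\qquad\sum_Un_U^2\le F_\lambda D_\lambda(u).$$
The same holds for $\mathcal U'$. For $\lambda\ge1/u$, the Efron–Stein inequality and Lemma 4 give
$$\mathbb E\big(f-\mathbb E[f\mid\mathcal G]\big)^2\le2\,\mathbb E[F_\lambda D_\lambda(u)]\le Cu^{3\sigma}a(\lambda)^2 .$$

*Step 3.* There are finitely many possible pairs of genealogies. For each, $\lambda^{-\beta}\mathbb E[\tilde F\mid\mathcal G]$ is a function of at most $2/u'$ masses. Gluing independent trees defines this function for all masses in $[u',u]$. It is bounded by $Cu'^{-2}$ and is non-decreasing in each mass. By thinning, multiplying all masses by $\theta\ge1$ multiplies it by at most $\theta^2$. These functions are thus Lipschitz uniformly in $\lambda\ge1$, and by the Arzelà–Ascoli theorem they form a totally bounded family.

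Choose $u$ small and then $u'$ small. Steps 1 and 2 show that, for large $\lambda$, $Y_\lambda$ is arbitrarily close in $L^2$ to a totally bounded set of functions of $(T,T')$. A diagonal argument concludes. ∎

Given any $\lambda_n\to\infty$, we can therefore pass to a subsequence along which $\lambda_n^{-\beta}F_{\lambda_ne^t}\to X_t$ in $L^2$ and almost surely, for all rational $t$. Each $X_t$ is a function of $(T,T')$, and is positive by Lemma 4(3). By (1), $X_t\le X_{t'}\le e^{t'-t}X_t$ for $t\le t'$.

So $X_t$ extends continuously to $t\in\mathbb R$, and by monotonicity the convergence is locally uniform. By (H1), almost surely for all boxes $P$,
$$\lambda_n^{-\beta}F_{\lambda_ne^t}(P)\to X_t(P):=X_{t+\log s(P)}(\omega_P)>0\quad\text{locally uniformly in }t.\tag{6}$$

**Lemma 8.** *Fix such a subsequence and $\ell>0$. Almost surely, the following holds for all separated boxes $P,Q$. If $X_t(P)/X_t(Q)$ is constant on $[-\ell,\ell]$, then $\log X_t(Q)$ is affine on $[-\ell,\ell]$.*

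*Proof.* Put $g(t)=\log X_t(Q)$ and $\psi(t)=\log X_t(\omega_P)$. Let $E$ be the set of $x$ for which $\psi(\cdot+x)-g$ is constant on $[-\ell,\ell]$.

If $x$ and $x+d$ belong to $E$, with $0<d<2\ell$, then $g(\cdot+d)-g$ is constant on $[-\ell,\ell-d]$. If this happens for arbitrarily small $d$, the continuous function $g$ is affine on $[-\ell,\ell]$. So if $g$ is not affine there, $E$ is countable.

The function $g$ and the set $E$ are determined by $s(Q)$, $\omega_Q$ and $\omega_P$. By (H1), (H5) and Fubini's theorem, the expected number of separated pairs with $g$ non-affine and $\log s(P)\in E$ is zero. ∎

## 8. The bound $\beta<1/2$ and the absence of oscillations

Fix $\varepsilon\in(0,1/8)$, and take $\eta,K$ from Proposition 5. There is $L>1$ such that, for all large $\lambda$, the event
$$\mathcal E_\lambda=\{\mathcal C_{\lambda,\lambda/L}\text{ contains two boxes of area at least }1/(KL)\}$$
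has probability at least $1-\eta/4$.

To see this, apply Proposition 5 with $B=\emptyset$ and $\Lambda=\lambda/L$, together with Lemma 4. When $L$ is large, with high probability the good boxes carry more than $F_\lambda/2$ in total, while each carries at most $D_\lambda(1/L)<F_\lambda/2$.

The two boxes in $\mathcal E_\lambda$ belong to the set
$$\mathcal B=\{P:\ w(P)\ge(KL)^{-2}\},$$
which is finite and does not depend on $\lambda$.

For a functional $\Psi$ that is superadditive in the sense of (2), define its *deficit*, for $\lambda\ge L$, by
$$\Delta_\lambda=\Psi_\lambda-\sum_{P\in\mathcal C_{\lambda,\lambda/L}}\Psi_\lambda(P)\ge0 .$$
Deficits at different scales add up, so they are small at most scales. The next lemma combines this with Proposition 5.

**Lemma 9.** *Let $\Psi,\Phi$ be superadditive functionals with $\mathbb E\Psi_\lambda=O(\lambda^\beta)$, and let $\Delta$ be the deficit of $\Psi$. Suppose that for some $\zeta>0$ and all large $\lambda$,*
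$$\mathbb P(\Delta_\lambda\le\zeta F_\lambda,\ \Phi_\lambda<F_\lambda)\le\eta.\tag{7}$$
*Then $\mathbb E\big((1-\varepsilon)F_\lambda-\Phi_\lambda\big)_+=o(\lambda^\beta)$.*

*Proof.* Let $B$ be the event in (7), and suppose that (7) holds for $\lambda\ge\lambda_1\ge L$. Put $\Lambda_j=(KL)^j\lambda_1$. Fix $n$ and let $\lambda>\Lambda_n$. For $1\le j\le n$, apply Proposition 5 with $\Lambda=\Lambda_j$. Write $\mathcal C^j$ for the set of good boxes and $N^j$ for the corresponding $N_\lambda$.

For each descendant $Q$, let $d(Q)\ge0$ be $\Psi_\lambda(Q)$ minus the sum of $\Psi_\lambda$ over the pieces of $Q$. By telescoping, $\sum_Qd(Q)\le\Psi_\lambda$.

For $P\in\mathcal C^j$, the deficit $\Delta_\lambda(P)$ is the sum of $d(Q)$ over the descendants $Q\subset P$ with $s(Q)>s(P)/L$. These satisfy $\lambda s(Q)\in(\Lambda_{j-1},\Lambda_j]$, so no $Q$ is counted twice. Hence
$$\sum_{j=1}^n\sum_{P\in\mathcal C^j}\Delta_\lambda(P)\le\Psi_\lambda .$$

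Every good box satisfies $F_\lambda(P)\le\Phi_\lambda(P)+\Delta_\lambda(P)/\zeta$. Summing over $\mathcal C^j$ and averaging over $j$,
$$(1-\varepsilon)F_\lambda-\Phi_\lambda\le\frac{\Psi_\lambda}{\zeta n}+\frac1n\sum_{j=1}^n(N^j-\varepsilon F_\lambda)_+ .$$
For fixed $n$, the last term has mean $o(\lambda^\beta)$. Let $\lambda\to\infty$ and then $n\to\infty$. ∎

We use Lemma 9 twice, together with the elementary inequality
$$1-\sum_i\sqrt{x_iy_i}\ge\frac12\sum_i(\sqrt{x_i}-\sqrt{y_i})^2,\tag{8}$$
valid for non-negative sequences with $\sum x_i\le1$ and $\sum y_i\le1$.

**Proposition 10.** $\beta<1/2$.

*Proof.* Suppose that $\beta\ge1/2$. By (8), the deterministic functional $\Psi_\lambda=\lambda^\beta$ is superadditive, and on $\mathcal E_\lambda$,
$$\lambda^{-\beta}\Delta_\lambda\ge\frac12\min_{U\times U'\in\mathcal B}\big(\sqrt{|U|}-\sqrt{|U'|}\big)^2 .$$
The right side does not depend on $\lambda$. It is almost surely positive, by (H5) and the independence of the trees. Since $Y_\lambda$ is tight, (7) holds with $\Phi=0$ and $\zeta$ small. Lemma 9 gives $a(\lambda)=o(\lambda^\beta)$, contradicting Proposition 6. ∎

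**Proposition 11.** *For every real $h$, we have $Y_{\lambda e^h}-Y_\lambda\to0$ in $L^1$ as $\lambda\to\infty$.*

*Proof.* Let $h\ne0$. By the tightness of $\log Y_\lambda$, we can choose $\ell>|h|$ such that, for all large $\lambda$, with probability at least $1-\eta/4$,
$$\big|\log(F_{\lambda e^\ell}/F_\lambda)-\beta\ell\big|\le\varepsilon\ell/|h|.\tag{9}$$
Take
$$\Psi_\lambda=\int_{-\ell}^{\ell}\sqrt{F_\lambda F_{\lambda e^t}}\,dt,\qquad\Phi_\lambda=e^{2\varepsilon-\beta h}F_{\lambda e^h}.$$
Both are superadditive, by (2) and the Cauchy–Schwarz inequality, and $\mathbb E\Psi_\lambda=O(\lambda^\beta)$. We claim that (7) holds for some $\zeta>0$ and all large $\lambda$.

Suppose not. Then there are $\lambda_n\to\infty$ such that, with probability at least $\eta/2$, all of the following hold at $\lambda=\lambda_n$:
$$\mathcal E_\lambda,\qquad\text{(9)},\qquad\Delta_\lambda\le F_\lambda/n,\qquad\Phi_\lambda<F_\lambda .$$
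Pass to a subsequence satisfying (6). With probability at least $\eta/2$, these four conditions hold together infinitely often. Fix such an outcome on which (6) and Lemma 8 also hold.

Since $\mathcal B$ is finite, the same two separated boxes $P,Q$ belong to $\mathcal C_{\lambda,\lambda/L}$ for infinitely many of these values of $\lambda$. For those values, once they are large, (8) gives
$$\Delta_\lambda\ge\frac12\int_{-\ell}^\ell\sqrt{F_\lambda F_{\lambda e^t}}\left(\sqrt{\frac{F_\lambda(P)}{F_\lambda}}-\sqrt{\frac{F_{\lambda e^t}(P)}{F_{\lambda e^t}}}\right)^2dt .$$
Divide by $\lambda^\beta$ and pass to the limit. We find that $X_t(P)/X_t$ is constant on $[-\ell,\ell]$, and the same is true for $Q$.

By Lemma 8, $\log X_t$ is then affine on $[-\ell,\ell]$. By (9), its slope is within $\varepsilon/|h|$ of $\beta$, so $\log(X_h/X_0)\ge\beta h-\varepsilon$. But $\Phi_\lambda<F_\lambda$ gives $\log(X_h/X_0)\le\beta h-2\varepsilon$. This contradiction proves the claim.

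Lemma 9 now gives $\mathbb E\big((1-\varepsilon)Y_\lambda-e^{2\varepsilon}Y_{\lambda e^h}\big)_+\to0$. As $\varepsilon$ is arbitrary, $\mathbb E(Y_\lambda-Y_{\lambda e^h})_+\to0$. Applying this with $-h$ at intensity $\lambda e^h$ controls the negative part. ∎

## 9. Proof of the theorem for rooted trees

By Lemmas 7 and 4(3), there is an increasing sequence $\lambda_n\to\infty$ with $Y_{\lambda_n}\to X$ in $L^2$, where $X$ is a positive function of $(T,T')$ with all moments finite. By Proposition 11 and the monotonicity of $F$, $Y_{\theta\lambda_n}\to X$ in probability, uniformly for $\theta$ in compact subsets of $(0,\infty)$.

Fix $\varepsilon\in(0,1)$, and take $\eta,K$ from Proposition 5. Fix $n$ so large that $\lambda_n\ge K$ and that, for all $k\ge n$ and $\theta\in[1/K,1]$,
$$\mathbb P\big(Y_{\theta\lambda_k}<(1-\varepsilon)Y_{\theta\lambda_n}\ \text{ or }\ Y_{\theta\lambda_n}<(1-\varepsilon)Y_{\theta\lambda_k}\big)\le\eta .$$
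Proposition 5 extends this comparison to every $\theta>1$. Apply it with
$$\Lambda=\lambda_n,\qquad\lambda=\theta\lambda_n,\qquad B=\{Y_{\nu\lambda_k/\lambda_n}<(1-\varepsilon)Y_\nu\}.$$
Summing over the good boxes and using (2), we get $Y_{\theta\lambda_k}\ge(1-\varepsilon)\lambda^{-\beta}(F_\lambda-N_\lambda)$. Therefore
$$\big\|\big((1-\varepsilon)^2Y_{\theta\lambda_n}-Y_{\theta\lambda_k}\big)_+\big\|_p\le C\theta^{-\sigma}.$$
The same bound holds with $n$ and $k$ exchanged. Let $k\to\infty$ with $\theta$ fixed. By Fatou's lemma,
$$\big\|\big((1-\varepsilon)^2Y_{\theta\lambda_n}-X\big)_+\big\|_p+\big\|\big((1-\varepsilon)^2X-Y_{\theta\lambda_n}\big)_+\big\|_p\le C\theta^{-\sigma}\qquad(\theta>1).\tag{10}$$

The right side is summable along $\theta=(1+\varepsilon)^j$, so both positive parts tend to $0$ almost surely along this sequence. Using the monotonicity of $F$ between consecutive terms and letting $\varepsilon\downarrow0$, we obtain
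$$Y_\lambda\to X\quad\text{almost surely.}$$
Summing (10) also shows that
$$Y^*:=\sup_{\lambda\ge1}Y_\lambda\in L^p.\tag{11}$$
By (H1), almost surely for all boxes $P$,
$$\lambda^{-\beta}F_\lambda(P)\to X(P):=s(P)^\beta X(\omega_P).\tag{12}$$

**From $\lambda$ to $n$.** Label the Poisson points in the order of their times $\theta_1<\theta_2<\cdots$. This realises the growing trees of Section 1, with $M_n=F_{\theta_n}$. Since $\theta_n/n\to1$, we get $n^{-\beta}M_n\to X$ almost surely.

The variable $M_n$ is independent of $\theta_n$, and $\mathbb P(\theta_n\le2n)\ge1/2$. Hence $\mathbb EM_n^k\le2\,\mathbb EF_{2n}^k\le C_kn^{k\beta}$ for every $k$, which gives convergence in every $L^k$.

**Unbounded support.** Take a random fork, with areas $s_1,s_2$. By (2) and (12),
$$X\ge s_1^\beta X'+s_2^\beta X'',$$
where $X',X''$ are independent copies of $X$, independent of the areas. By Proposition 10, $2\cdot4^{-\beta}>1$. So by (H5), $s_1^\beta+s_2^\beta>1$ with positive probability. The essential supremum of $X$ therefore cannot be finite. ∎

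## 10. Proof of the theorem for unrooted trees

Now $T$ and $T'$ are binary. Let $F^\circ_\lambda$ be the largest size of a subset of $\Pi_\lambda$ whose coordinates induce the same unrooted tree. Call a finite family of separated boxes *$\circ$-compatible* if choosing one point in each gives such a set. Define
$$X^\circ=\sup\Big\{\sum_iX(P_i):\ (P_i)\text{ is }\circ\text{-compatible}\Big\}\ge X .$$
Rooted agreement sets in the boxes of such a family combine into an unrooted agreement set. So (12) gives $\liminf\lambda^{-\beta}F^\circ_\lambda\ge X^\circ$.

For the upper bound we need an almost sure version of Lemma 4(2). With $\mathcal N$ as in its proof, put
$$Z^*=\sup_{P\in\mathcal N}s(P)^\sigma Y^*(\omega_P).$$
By (H1) and (11), $\mathbb E(Z^*)^p\le4\,\mathbb E(Y^*)^p<\infty$. Since $\beta\ge\gamma$, every box of area at least $1/\lambda$ satisfies $F_\lambda(P)\le4Z^*\lambda^\beta s(P)^{\rho+3\sigma}$.

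For $2^{j-1}\le\lambda\le2^j$, the boxes of a comb with area less than $1/\lambda$ contain at most $R_{2^j}$ points. By Lemma 2, $\sum_j2^{-j\beta}R_{2^j}<\infty$ almost surely. Hence, almost surely, for all $u$,
$$\limsup_{\lambda\to\infty}\lambda^{-\beta}D_\lambda(u)\le4Z^*Wu^{3\sigma}.\tag{13}$$

Let $A$ be optimal for $F_\lambda^\circ$, with $\#A\ge2$ and common unrooted tree $\tau$. The roots of $T$ and $T'$ attach to edges $e$ and $e'$ of $\tau$. Remove the path joining the midpoints of $e$ and $e'$. This splits $A$ into sets $A_1,\dots,A_k$, listed along the path.

Each $A_i$ is a clade, with the same rooted shape, for both rootings. Let $U_i$ be the subtree of $T$ containing this clade and rooted at its parent branch point in $T$, and define $U_i'$ likewise. Then $(U_i)$ is aligned, and so is the reverse of $(U_i')$. Thus the boxes $U_i\times U_i'$ form a comb. In particular $F_\lambda^\circ\le D_\lambda(1)$.

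Fix $u,u'\in(0,1)$. The boxes of this comb with area at most $u$ contain at most $D_\lambda(u)$ points of $A$. There are at most $1/u$ other boxes. In each of them, follow the heavy path from the root of the tree of $A_i$, and keep the boxes of the light children of area greater than $u'$. This loses at most $1+D_\lambda(u')$ points each time.

The boxes kept form a $\circ$-compatible family. By (4), they belong to the finite set $\{P:w(P)>u'^2\}$. So (12) and (13) give
$$\limsup_{\lambda\to\infty}\lambda^{-\beta}F_\lambda^\circ\le X^\circ+4Z^*W\big(u^{3\sigma}+u'^{3\sigma}/u\big).$$
Let $u'\downarrow0$ and then $u\downarrow0$. This proves $\lambda^{-\beta}F^\circ_\lambda\to X^\circ$ almost surely.

The bound $F^\circ_\lambda\le D_\lambda(1)$ and Lemma 4(2) control all moments, so $X^\circ$ is finite. The passage to $M_n^\circ$ is as in Section 9. Since $X^\circ\ge X$, the limit is positive and has unbounded support. ∎

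## Appendix. Verification of (H1)–(H5)

Write $\bar\alpha=1-1/\alpha$. We use the following known facts about the $\alpha$-stable tree, rooted at a random leaf.

**(a)** It is the genealogical tree of a conservative pure-jump fragmentation ([Mi]; see [CH, §4.1]). Fragmentations have the extended branching property: given the process up to a stopping line, the stopped blocks evolve as independent rescaled copies of the process [Be2, Lemma 3.14]. After a time change, minus the logarithm of the mass of the fragment containing a random leaf is a driftless subordinator with infinite Lévy measure.

**(b)** The bush masses of a random leaf have the Poisson–Dirichlet law $\mathrm{PD}(\bar\alpha,\bar\alpha)$. Given their masses, the subtrees hanging from the path to this leaf are independent rescaled copies of $T$ [HPW].

**(c)** Given $t_n$, the masses of the parts of $T$ growing from its edges and branch vertices have a Dirichlet law, whose parameters are Marchal's weights divided by $\alpha$. The part growing from an edge, with its two endpoints, is an independent rescaled copy of $T$ with its root and a random leaf. This is the Pólya urn description of Marchal's algorithm; see [A1] and [CH, §2.3].

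The Yule tree is the genealogical tree of the fragmentation with uniform binary splits, and it also has the branching property in (a).

**(H1).** Sample an auxiliary i.i.d. sequence of leaves. Label each proper subtree $U$ by $(i,j)$, the smallest indices of sampled leaves in $U$ and in $U^*$. Then $U$ is the block containing $i$ just after it separates from $j$. For each fixed list of $k$ labels, stop the corresponding blocks at these separation times and apply the extended branching property. Summing over all lists gives (H1).

**(H2).** A driftless subordinator with infinite Lévy measure almost surely jumps over any given level [Be1, Chapter III]. So a random leaf lies in a member of $\mathcal L(u)$. In the Yule tree this is immediate.

**(H3).** In the stable case, take any $q\in(\bar\alpha,1)$. In size-biased order, the $j$-th bush mass of a random leaf is $V_j\prod_{i<j}(1-V_i)$, with independent $V_i\sim\mathrm{Beta}(1-\bar\alpha,(i+1)\bar\alpha)$. Its moment of order $k>0$ is $O(j^{-k/\bar\alpha})$. By Minkowski's inequality, the sum $\Sigma$ of the $q$-th powers of these masses has all moments.

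Let $U_j$ be the subtrees hanging from the path to the first sampled leaf. Decompose each of them along the path to its own first sampled leaf, and continue recursively. Every branch point eventually lies on one of these paths. Let $S_n$ be the supremum in (H3) when only bushes rooted on paths of the first $n$ generations are counted. Then $S_0=0$, $S_n\uparrow S-1$, and
$$S_{n+1}\le\Sigma+1+\sup_j|U_j|^qS_n(\hat U_j).$$
For $k>1/q$, (b) gives
$$\|S_{n+1}\|_k\le\|\Sigma\|_k+1+\Big(\mathbb E\sum_j|U_j|^{qk}\Big)^{1/k}\|S_n\|_k .$$
The last coefficient is less than $1$, so $S\in L^k$.

In the Yule tree, take $q=1/2$. A leaf has one bush at each depth $n$. The largest $q$-th power of a mass at depth $n$ has $L^k$ norm at most $(2/(1+qk))^{n/k}$. This is summable for $k>2$.

**(H4).** In the stable case, mark independent random leaves $y\in T$ and $y'\in T'$. Let $\tilde a(\lambda)$ be the mean largest size of a set $A\subset\Pi_\lambda$ such that $A\cup\{(y,y')\}$ is an agreement set. Clearly $\tilde a\le a$. Conversely, complete $(y,y')$ to a random fork and use the other box. With (1), this gives $\tilde a\ge c\,a$.

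Cut each tree at the branch point of its root, its marked leaf and one more random leaf. Match the three corresponding parts, with their endpoints. By (c),
$$\tilde a(\lambda)\ge3\,\mathbb E\,\tilde a(\lambda\xi),$$
where $\xi$ is a product of independent $\mathrm{Beta}(\bar\alpha,1)$ and $\mathrm{Beta}(\bar\alpha',1)$ variables. We have
$$3\,\mathbb E\xi^\gamma=\frac{3}{(1+\gamma/\bar\alpha)(1+\gamma/\bar\alpha')}.$$
At $\gamma=\rho_0:=(1/\bar\alpha+1/\bar\alpha')^{-1}$, the denominator is at most $9/4$. So we can choose $\gamma\in(\rho_0,1)$ with $3\,\mathbb E\xi^\gamma>1$. We then choose $q,q'$ close enough to $\bar\alpha,\bar\alpha'$ that $\rho<\gamma$.

Take $\delta>0$ with $3\,\mathbb E[\xi^\gamma;\ \delta\le\xi\le1-\delta]\ge1$. For any $\lambda_0>0$,
$$\tilde a(\lambda)\ge\delta^\gamma(\lambda/\lambda_0)^\gamma\,\tilde a(\lambda_0)\qquad(\lambda\ge\lambda_0).$$
Indeed, this holds on $[\lambda_0,\lambda_0/\delta]$ by monotonicity, and the recursion repeatedly extends the range by a factor $1/(1-\delta)$. This proves (H4).

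In the Yule model, matching the first splits gives $a(\lambda)\ge2\,\mathbb Ea(\lambda\xi)$, where $\xi$ is a product of two independent uniform variables. The same argument applies with $\gamma=2/5>\rho=1/4$, because $2/(1+\gamma)^2>1$.

**(H5).** In the stable case, any two disjoint proper subtrees correspond to two non-root edges of $t_n$ when $n$ is large. They are then disjoint unions of the parts in (c), and they omit the part of the root edge. For each of the countably many such choices, their masses have a joint density. For $n=2$ this density is positive on the open simplex, which gives the statement on the fork.

In the Yule tree, masses are products of uniform splits. The masses of two given disjoint subtrees have a joint density, unless they are the two subtrees at the first branch point. If this exception occurs in both trees, the areas have the form $(VV',(1-V)(1-V'))$ with $V,V'$ independent and uniform. This pair has a density, since the Jacobian is $V-V'$, and its support contains $(1/4,1/4)$. ∎

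## References

[AB+] A. Adhikari, J. Borga, T. Budzinski, W. Da Silva, D. Sénizergues. The longest increasing subsequence of Brownian separable permutons. arXiv:2506.19123.

[A1] D. Aldous. Recursive self-similarity for random trees, random triangulations and Brownian excursion. *Ann. Probab.* 22 (1994).

[A2] D. Aldous. Largest common substructures in probabilistic combinatorics. Open problem note, www.stat.berkeley.edu/~aldous/Research/OP/common_subs.pdf.

[A3] D. Aldous. On the largest common subtree of random leaf-labeled binary trees. *SIAM J. Discrete Math.* 36 (2022), 299–314.

[Bä+] J. Bäumler, C. Kerriou, B. Lodewijks, J. Martin, E. Powierski, M. Z. Rácz, A. Sridhar. On the largest common subtree of uniform attachment trees. arXiv:2609.30098.

[B+] D. I. Bernstein, L. S. T. Ho, C. Long, M. Steel, K. St. John, S. Sullivant. Bounds on the expected size of the maximum agreement subtree. *SIAM J. Discrete Math.* 29 (2015), 2065–2074.

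[Be1] J. Bertoin. *Lévy Processes.* Cambridge University Press, 1996.

[Be2] J. Bertoin. *Random Fragmentation and Coagulation Processes.* Cambridge University Press, 2006.

[BMS] D. Bryant, A. McKenzie, M. Steel. The size of a maximum agreement subtree for random binary trees. In *BioConsensus*, DIMACS Series, AMS, 2003.

[BS] T. Budzinski, D. Sénizergues. Maximum agreement subtrees and Hölder homeomorphisms between Brownian trees. *J. Éc. polytech. Math.* 11 (2024), 395–430.

[CH] N. Curien, B. Haas. The stable trees are nested. arXiv:1207.5418.

[HPW] B. Haas, J. Pitman, M. Winkel. Spinal partitions and invariance under re-rooting of continuum random trees. *Ann. Probab.* 37 (2009).

[K] A. Khezeli. An improved lower bound on the largest common subtree of random leaf-labeled binary trees. arXiv:2208.05148.

[LP] G. Last, M. Penrose. *Lectures on the Poisson Process.* Cambridge University Press, 2017.

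[Ma] P. Marchal. A note on the fragmentation of a stable tree. *Fifth Colloquium on Mathematics and Computer Science*, DMTCS Proceedings, 2008.

[Mi] G. Miermont. Self-similar fragmentations derived from the stable tree I: splitting at heights. *Probab. Theory Related Fields* 127 (2003).
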